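\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\ac}{\mathcal{A}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\tc}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimal Discrepancy in Random Latin Squares\thanks{MSC codes: 05B15, 05C65, 05C80.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
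\maketitle

\begin{abstract}
We compare two random $n\times n$ arrays on $n$ symbols: $\LL$, the uniformly random Latin square, and $\X$, the array with independent uniform entries. We show that exponential moments of linear statistics of $\LL$ are bounded in terms of those of $\X$, at the cost of a factor $\e^{O(n)}$. Together with a switching argument, this implies that the second eigenvalue of $\LL$, viewed as a trilinear form, is at most an absolute constant with probability tending to one. Consequently, almost every Latin square meets every box $T$ in $\vol(T)/n+O(\sqrt{\vol(T)})$ points, and permutations with this property exist in every dimension. Both statements were conjectured by Linial and Luria.
\end{abstract}

\section{Introduction}

A \emph{Latin square} of order $n$ is an $n\times n$ array of \emph{symbols} from $[n]=\{1,\dots,n\}$ in which each row and each column is a permutation of $[n]$. We identify an array $A$ with the set of triples $(i,j,A(i,j))$, and for $f:[n]^3\to\R$ we write
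\[
f(A):=\sum_{i,j}f(i,j,A(i,j)).
\]
Let $\lc_n$ be the set of Latin squares of order $n$, and let $\LL$ be a uniformly random element of $\lc_n$. A much simpler model is the array $\X$ whose $n^2$ entries are independent and uniform on $[n]$.

All logarithms are natural, $\|\cdot\|$ is the Euclidean norm, and the constants implied by $O(\cdot)$ are absolute. An event holds \emph{asymptotically almost surely} (\emph{a.a.s.}) if its probability tends to $1$ as $n\to\infty$.

Our first result carries tail estimates over from $\X$ to $\LL$.

\begin{theorem}\label{thm:compare}
There is a constant $C$ such that for every $n$ and every $f:[n]^3\to[-1,1]$,
\[
\E\,\e^{f(\LL)/2}\le \e^{Cn}\left(\E\,\e^{f(\X)}\right)^{1/2}.
\]
\end{theorem}

Our approach resembles the work of Dudek, Frieze, Ruci\'nski and \v{S}ileikis \cite{DFRS} on random regular hypergraphs. They write the regular object as a random sequence and compare a long initial part of it, term by term, with an independent sequence. They then modify the object by switchings confined to a \emph{green} part, so that a \emph{red} part survives. Both steps have loose analogues here. For Latin squares the conditional probabilities of the sequence are not known explicitly, so we compare them with the independent ones on average, by means of entropy.

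In Section~\ref{sec:prelim} we turn a Latin square into a sequence. In Section~\ref{sec:compare} we bound the entropy of each term, so accurately that the errors sum to $O(n)$, and deduce Theorem~\ref{thm:compare}. That theorem says nothing about deviations much smaller than $n$. For these we use red and green switchings, described in Section~\ref{sec:switch}. In Section~\ref{sec:heavy} we combine the two tools to obtain the following application.

A \emph{$q$-dimensional permutation} of order $n$ is a set $A\subset[n]^{q+1}$ which meets every axis-parallel line exactly once. For $q=2$ this is a Latin square. A \emph{box} is a set $T=T_1\times\dots\times T_{q+1}$ with $T_i\subset[n]$, and its \emph{volume} is $\vol(T):=\prod_i|T_i|$. Linial and Luria \cite{LL16} conjectured that for every $q\ge2$ there are arbitrarily large $q$-dimensional permutations $A$ such that
\begin{equation}\label{eq:LL}
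\Big|\,|A\cap T|-\frac{\vol(T)}{n}\Big|\le C_q\sqrt{\vol(T)}\qquad\text{for every box }T,
\end{equation}
where $C_q$ depends only on $q$. They also conjectured that $\LL$ satisfies \eqref{eq:LL} a.a.s.

Inequality \eqref{eq:LL} forces every box disjoint from $A$ to have volume at most $C_q^2n^2$. Using the method of Keevash \cite{Kee}, Linial and Luria constructed Latin squares with this weaker property, and they showed that the empty boxes of $\LL$ a.a.s.\ have volume $O(n^2\log^2n)$. They also noted that every group table has an empty box of volume $\Omega(n^{33/14})$. The closest result to \eqref{eq:LL} that we know of is due to Kwan and Sudakov.

\begin{theorem}[\cite{KS}]\label{thm:KS}
A.a.s., for every box $T\subset[n]^3$,
\[
\Big|\,|\LL\cap T|-\frac{\vol(T)}{n}\Big|=O\left(\sqrt{\vol(T)}\,\log n+n\log^2n\right).
\]
\end{theorem}

\noindent Its proof passes from Latin rectangles to Latin squares by an estimate of McKay and Wanless \cite{MW}, which costs a factor $\e^{O(n\log^2n)}$. The factor in Theorem~\ref{thm:compare} is only exponential in $n$, as is the number of boxes.

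We prove a statement stronger than \eqref{eq:LL}. For $x\in\R^n$ let $\Sigma x:=\sum_ix_i$. Following Friedman and Wigderson \cite{FW}, define the \emph{second eigenvalue} of a Latin square $L$ by
\[
\lambda(L):=\max_{\|x\|=\|y\|=\|z\|=1}\Big|\sum_{(i,j,k)\in L}x_iy_jz_k-\frac{\Sigma x\,\Sigma y\,\Sigma z}{n}\Big|.
\]

\begin{theorem}\label{thm:eigen}
There is a constant $C$ such that $\lambda(\LL)\le C$ a.a.s.
\end{theorem}

\noindent Both conjectures of Linial and Luria follow.

\begin{corollary}\label{cor:LL}
There is a constant $C$ for which the following hold.
\begin{itemize}
\item[(i)] A.a.s.\ $\LL$ satisfies \eqref{eq:LL} with $C_2=C$.
\item[(ii)] For every $q\ge2$ and every $n$, some $q$-dimensional permutation of order $n$ satisfies \eqref{eq:LL} with $C_q=C^{q-1}$.
\end{itemize}
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

We write $H$ for entropy and $D(\xi\,\|\,\zeta)$ for the relative entropy of the law of $\xi$ with respect to that of $\zeta$. The next two inequalities are standard consequences of Jensen's inequality. If $\xi$ always lies in a finite set $A(\eta)$ determined by $\eta$, then for every real function $\phi$
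\begin{equation}\label{eq:gibbs}
H(\xi\mid\eta)+\E\,\phi(\eta,\xi)\le\E\log\sum_{k\in A(\eta)}\e^{\phi(\eta,k)}.
\end{equation}
For every real function $\psi$,
\begin{equation}\label{eq:dv}
\E\,\psi(\xi)\le D(\xi\,\|\,\zeta)+\log\E\,\e^{\psi(\zeta)}.
\end{equation}

We also need a form of Shearer's inequality \cite{CGFS}. Let $\xi,\zeta$ be random vectors, where $\zeta$ has independent coordinates. Let $\mathbf J$ be a random set which contains each index with probability at most $\beta$. Then
\begin{equation}\label{eq:shearer}
\sum_J\Prob(\mathbf J=J)\,D(\xi_J\,\|\,\zeta_J)\le\beta\,D(\xi\,\|\,\zeta).
\end{equation}
Indeed, the chain rule expresses $D(\xi\,\|\,\zeta)$ as a sum of nonnegative terms, one for each index. By convexity, $D(\xi_J\,\|\,\zeta_J)$ is at most the sum of the terms indexed by $J$.

Our only nonelementary tool is Gurvits's sharpening of a theorem of Schrijver \cite{S}. Here $0^0=1$.

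\begin{theorem}[\cite{G}]\label{thm:gurvits}
A $d$-regular bipartite graph with $n$ vertices on each side has at least
\[
d^n\,\frac{d!}{d^d}\left(\frac{d-1}{d}\right)^{(d-1)(n-d)}
\]
perfect matchings.
\end{theorem}

Set
\[
b_d:=\sum_{s=1}^n\log\frac{ds}{n}+\frac{n}{2d}=\log\frac{n!}{n^n}+n\log d+\frac{n}{2d},\qquad d=1,\dots,n.
\]

\begin{proposition}\label{prop:count}
$\log|\lc_n|\ge\sum_{d=1}^nb_d-O(n)$.
\end{proposition}

\begin{proof}
Build a Latin square row by row. When $d$ rows remain, the next row is any perfect matching of a $d$-regular bipartite graph. We have $d!/d^d\ge\sqrt d\,\e^{-d}$ and $(1-1/d)^{d-1}\ge\e^{-1+1/(2d)}$. So by Theorem~\ref{thm:gurvits} the logarithm of the number of choices is at least
\[
n\log d-n+\frac n{2d}+\frac12\log d-\frac12=b_d-\frac12\log\frac nd-O(1).
\]
Finally, $\sum_d\log(n/d)\le n$.
\end{proof}

Let $\Y$ be a random Latin square with an \emph{arbitrary} distribution, and put
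\[
K:=\log|\lc_n|-H(\Y)\ge0.
\]
Let $i_1,\dots,i_n$ and $j_1,\dots,j_n$ be uniformly random orderings of the rows and of the columns, independent of each other and of $\Y$. From now on every entropy $H$ is conditional on these two orderings. This does not affect $H(\Y)$.

We read the rows in the order $i_n,\dots,i_1$, and each row in the order $j_n,\dots,j_1$. The entry $\Y(i_d,j_s)$ is read at \emph{step} $(d,s)$. Regard row $i_d$ as a perfect matching $M_d$ from columns to symbols, and let
\[
G_d:=M_1\cup\dots\cup M_d.
\]
The graph $G_d$ is $d$-regular and is determined by the rows read before $i_d$. Define
\[
h_{d,s}:=H\big(M_d(j_s)\mid G_d,M_d(j_n),\dots,M_d(j_{s+1})\big),\qquad
h_d:=\sum_{s=1}^nh_{d,s}=H(M_d\mid G_d).
\]
By the chain rule,
\begin{equation}\label{eq:chain}
H(M_1,\dots,M_m\mid G_m)\le h_1+\dots+h_m,\qquad m\le n.
\end{equation}
In particular, $H(\Y)\le\sum_dh_d$.

A symbol is \emph{available} at step $(d,s)$ if it is adjacent to $j_s$ in $G_d$ and differs from $M_d(j_n),\dots,M_d(j_{s+1})$. The symbol $M_d(j_s)$ is always available.

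Let $\Gamma_d$ be the digraph on the columns in which $u\to v$ if $u\ne v$ and $u$ is adjacent to $M_d(v)$ in $G_d$. All its in-degrees and out-degrees equal $d-1$, and it is independent of the ordering of the columns. Let $B_d$ be the random digraph on $[n]$ which contains each of the $n(n-1)$ possible arcs independently with probability $p_d:=(d-1)/(n-1)$. We measure the distance between their (unconditional) laws by
\[
\kappa_d:=D(\Gamma_d\,\|\,B_d).
\]

\section{Comparing $\LL$ with $\X$}\label{sec:compare}

Fix $f:[n]^3\to[-1,1]$ and let
\[
F:=\E f(\Y)-\log\E\,\e^{f(\X)}.
\]
Our aim is to show that $F\le2K+O(n)$. The comparison with $\X$ is made at the early steps, where a positive $F$ forces a loss of entropy.

\begin{lemma}\label{lem:early}
If $d,s>n/10$, then
\[
h_{d,s}\le\log\frac{ds}{n}-\frac F{n^2}+O\left(\frac1n\right).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:gibbs} to the set of available symbols, with $\phi=f(i_d,j_s,k)$. The cell $(i_d,j_s)$ is uniform and independent of $\Y$, so the left-hand side is $h_{d,s}+\E f(\Y)/n^2$.

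Condition on $\Y$ and on $(i_d,j_s)=(i,j)$. A symbol $k\neq\Y(i,j)$ is available exactly when it occurs in column $j$ in one of the rows $i_1,\dots,i_{d-1}$, and in row $i$ in one of the columns $j_1,\dots,j_{s-1}$. This has probability $(d-1)(s-1)/(n-1)^2\le ds/n^2$. Put $m_{ij}:=n^{-1}\sum_k\e^{f(i,j,k)}\ge1/\e$. By Jensen's inequality, the conditional expectation of the logarithm in \eqref{eq:gibbs} is at most
\[
\log\Big(\e+\frac{ds}{n}m_{ij}\Big)=\log\frac{ds}n+\log m_{ij}+O\left(\frac1n\right).
\]
Now average over $(i,j)$ and use $\sum_{i,j}\log m_{ij}=\log\E\,\e^{f(\X)}$.
\end{proof}

It remains to show that this loss cannot be made up later. The argument above has an error of order $n/(ds)$ at step $(d,s)$, and these errors sum to order $n\log^2n$. The next two propositions, proved in Section~\ref{sec:remaining}, do better. Set
\[
d_0:=1025,\qquad t_d:=\lceil nd^{-3/4}\rceil.
\]

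\begin{proposition}\label{prop:middle}
If $d\ge d_0$ and $s>t_d$, then
\[
h_{d,s}\le\log\frac{ds}n+O\left(\Big(\frac n{ds}\Big)^{3/2}\right).
\]
\end{proposition}

\begin{proposition}\label{prop:last}
If $d\ge d_0$, then
\[
\sum_{s\le t_d}h_{d,s}\le\sum_{s\le t_d}\log\frac{ds}n+\frac n{2d}+4d^{-3/2}\kappa_d+O\left(1+nd^{-5/4}\right).
\]
\end{proposition}

These bound $h_d$ in terms of $\kappa_d$. Conversely, $\kappa_d$ can be bounded in terms of the total excess
\[
U:=\sum_{d=1}^n\max\{h_d-b_d,0\}.
\]

\begin{lemma}\label{lem:kappa}
For $d\ge2$ we have $\kappa_d\le K+2U+O(n\log d)$.
\end{lemma}

\begin{proof}
To specify $\Y$, give $M_d$, then $G_{d-1}$, then the rows which make up $G_{d-1}$, and then the rows which make up the complement of $G_d$. The reverse of a uniform ordering is uniform, so \eqref{eq:chain} applies to both groups of rows. Hence
\[
H(\Y)\le\log n!+H(G_{d-1}\mid M_d)+\sum_{a\le d-1}b_a+\sum_{a\le n-d}b_a+2U.
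\]
By Proposition~\ref{prop:count}, $H(\Y)\ge\sum_{a\le n}b_a-K-O(n)$. From the definition of $b_a$,
\[
\sum_{a\le n}b_a-\sum_{a\le d-1}b_a-\sum_{a\le n-d}b_a\ge\log n!+n\log\binom{n-1}{d-1}-\sum_{a\le d-1}\frac n{2a}.
\]
Therefore
\[
H(G_{d-1}\mid M_d)\ge n\log\binom{n-1}{d-1}-K-2U-O(n\log d).
\]
Given $M_d$, the graphs $G_{d-1}$ and $\Gamma_d$ determine each other. So the right-hand side is also a lower bound on the unconditional entropy of $\Gamma_d$. Since $\Gamma_d$ has exactly $n(d-1)$ arcs,
\[
\kappa_d\le-n\log\left[\binom{n-1}{d-1}p_d^{\,d-1}(1-p_d)^{n-d}\right]+K+2U+O(n\log d).
\]
The bracket is the largest point probability of a binomial distribution with variance at most $d$. By Chebyshev's inequality it is $\Omega(d^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
By increasing $C$ we may assume that $n$ is large. For $d<d_0$ put $\eps_d:=n$. Then $h_d\le n\log d\le b_d+\eps_d$. For $d\ge d_0$ we have
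\[
\sum_{s>t_d}\Big(\frac n{ds}\Big)^{3/2}\le2\Big(\frac nd\Big)^{3/2}t_d^{-1/2}\le2nd^{-9/8}.
\]
Thus Propositions~\ref{prop:middle} and~\ref{prop:last} and Lemma~\ref{lem:kappa} give $h_d\le b_d+\eps_d$ with
\[
\eps_d:=C_0\left(1+nd^{-9/8}\right)+4d^{-3/2}(K+2U),
\]
where $C_0$ is an absolute constant. Since $\sum_{d\ge d_0}4d^{-3/2}\le1/4$,
\[
U\le\sum_d\eps_d\le\frac{K+2U}4+O(n).
\]
It follows that $U\le K/2+O(n)$, and then that $\sum_d\eps_d\le K/2+O(n)$.

Now sum the same bounds again, but at the steps with $d,s>n/10$ use Lemma~\ref{lem:early} in place of Proposition~\ref{prop:middle}. For large $n$ all these steps have $d\ge d_0$ and $s>t_d$, and there are $\gamma n^2$ of them, with $\gamma\ge0.81$. We obtain
\[
\sum_db_d-K-O(n)\le H(\Y)\le\sum_db_d+\frac K2-\gamma F+O(n).
\]
Hence $F\le2K+O(n)$, whatever the distribution of $\Y$.

Finally, take $\Prob(\Y=L)$ proportional to $\e^{f(L)/2}$. For this distribution
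\[
\log\E\,\e^{f(\LL)/2}=\frac12\E f(\Y)-K=\frac12\log\E\,\e^{f(\X)}+\frac F2-K,
\]
and $F/2-K\le Cn$.
\end{proof}

\section{Changing one red entry}\label{sec:switch}

Apart from the constants, the next lemma is due to Allsop and Morris \cite{AM}. We include a proof to keep the paper self-contained. Our two switchings are related to those of Pittenger \cite{P} and of Cavenagh, Greenhill and Wanless \cite{CGW}.

\begin{lemma}\label{lem:spread}
If a set $P\subset[n]^3$ uses at most $n/10$ rows and at most $n/10$ columns, then
\[
\Prob(P\subset\LL)\le(40/n)^{|P|}.
\]
\end{lemma}

Given an array and two of its columns $j,j'$, let $\Delta(j,j')$ be the digraph on the symbols which has, for each row $i$, an arc named $i$ from the entry in cell $(i,j)$ to the entry in cell $(i,j')$. To \emph{reverse} an arc is to exchange these two entries. Both columns are permutations exactly when $\Delta(j,j')$ is a union of disjoint directed cycles.

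\begin{proof}
We may assume that $P$ is nonempty and lies in some Latin square. Call the rows and columns used by $P$ \emph{red}, and the others \emph{green}. An arc has the color of its row. Fix $(r,c,s)\in P$. Let $\Sc$ be the set of Latin squares containing $P\setminus\{(r,c,s)\}$, and let $\ac\subset\Sc$ consist of those containing $P$. By induction, it suffices to prove $|\ac|\le40|\Sc|/n$. Apart from $(r,c)$, each cell altered below lies in a green row or a green column, so we never leave $\Sc$.

A square $L\in\Sc\setminus\ac$ determines a symbol $s'$, a row $r'$, and columns $c_1,c_2$ by
\begin{equation}\label{eq:decode}
L(r,c)=s',\qquad L(r',c)=s,\qquad L(r,c_1)=s,\qquad L(r',c_2)=s'.
\end{equation}
Let $\tc$ be the set of such squares in which $c_1=c_2$ and both $r'$ and $c_1$ are green.

\medskip\noindent\emph{First switching.}
Let $L\in\ac$. Choose a green row $r'$ and put $s':=L(r',c)$. We require the columns $c',c''$ defined by $L(r,c')=s'$ and $L(r',c'')=s$ to be green. The maps $r'\mapsto c'$ and $r'\mapsto c''$ are bijections, so there are at least $0.7n$ choices.

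In each of the rows $r$ and $r'$, exchange the symbols $s$ and $s'$. If $c'=c''$, the result is a Latin square. Otherwise only the columns $c',c''$ fail to be permutations, and $\Delta(c',c'')$ consists of cycles and two directed paths from $s$ to $s'$. Reverse one of these paths, chosen by a fixed rule. In either case we obtain a square $L'\in\Sc\setminus\ac$.

From $L'$ we read off $s'$ and $r'$ by \eqref{eq:decode}. If we also know $(c',c'')$, we can recover $L$, because the reversed arcs (if any) form the unique directed path from $s'$ to $s$. The columns $c_1,c_2$ of $L'$ belong to $\{c',c''\}$. So if $c_1\ne c_2$, there are at most two possibilities for $(c',c'')$. If $c_1=c_2$, then $L'\in\tc$ and there are at most $2n$. Thus
\begin{equation}\label{eq:first}
0.7n|\ac|\le2|\Sc|+2n|\tc|.
\end{equation}

\medskip\noindent\emph{Second switching.}
Let $L\in\tc$, with $s',r',c_1$ as in \eqref{eq:decode}. Choose a green column $g$ in which both $s$ and $s'$ occur in green rows. There are at least $0.7n$ choices. Necessarily $g\notin\{c,c_1\}$, so these two rows differ from $r$ and $r'$. We will produce a square $L'$ in which row $r$ is unchanged, and row $r'$ changes only by the exchange of its entries in columns $c_1$ and $g$. Then \eqref{eq:decode}, applied to $L'$, returns $s',r',c_1$ and $c_2=g$.

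If the arcs $r$ and $r'$ lie on different cycles of $\Delta(c_1,g)$, reverse the cycle through $r'$. A given $L'$ arises in this way from at most one pair $(L,g)$.

Suppose that they lie on the same cycle. Deleting them leaves two vertex-disjoint \emph{segments}. Each segment contains a green arc, namely the arc entering $s$ or the arc entering $s'$. Let $\ell\le\ell'$ be the numbers of green arcs on the two segments, with ties broken by a fixed rule. Choose, independently and uniformly, a green arc $x$ on the first segment and a green arc $y$ on the second. Deleting $x$ and $y$ from the cycle leaves two paths, $\Pi$ through $r$ and $\Pi'$ through $r'$.

Erase the columns $c_1$ and $g$. Each row now lacks the two ends of its arc. Say that $x$ lacks $a,a'$ and $y$ lacks $b,b'$; these four symbols are distinct. For each remaining column draw an arrow from its entry in row $x$ to its entry in row $y$. The arrows form cycles and two paths from $\{b,b'\}$ to $\{a,a'\}$. Take one of these paths by a fixed rule, say from $b$ to $a$, and exchange the entries of rows $x$ and $y$ in its columns. Now $x$ lacks $b,a'$ and $y$ lacks $a,b'$.

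Thus the four ends of $\Pi$ and $\Pi'$ are paired in a new way. Either each path closes into its own cycle, or they form a single cycle in which they point in opposite directions. In both cases we can orient the missing pairs into directed cycles so that $\Pi'$ is reversed, while $\Pi$ and all the other old cycles keep their directions. Refilling the two columns accordingly gives $L'$.

We bound the total probability of reaching a given $L'$ in this way. The square $L'$ determines $r',c_1,g$. It also determines $m:=\ell+\ell'$, which is the number of green arcs other than $r'$ on the cycle or cycles through $r$ and $r'$. Fix $\ell\le m/2$. The first segment consisted of a piece of $\Pi$ with some number $i<\ell$ of green arcs, the arc $x$, and a piece of $\Pi'$ with $\ell-1-i$ green arcs. In $L'$, walk away from $r$ along the first piece to the $(i+1)$st green arc, and away from $r'$ along the second piece to the $(\ell-i)$th green arc. These are the two new arcs at $a$ and at $a'$, so they are $x$ and $y$ in some order.

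Allowing for the directions of the two walks, there are at most $4\ell$ possibilities for $\{x,y\}$. Each gives at most two possibilities for $L$. Indeed, we must exchange back one of two paths in rows $x,y$, after which the direction of every cycle is forced. Each such $(L,g)$ selects $x,y$ with probability $1/(\ell\ell')\le2/(\ell m)$. So the total probability is at most
\[
\sum_{\ell\le m/2}8\ell\cdot\frac2{\ell m}\le8.
\]

The two cases together give $0.7n|\tc|\le9|\Sc|$. Substituting this in \eqref{eq:first} yields $|\ac|\le40|\Sc|/n$.
\end{proof}

\section{Taking care of heavy triples}\label{sec:heavy}

In this section we prove Theorem~\ref{thm:eigen} and Corollary~\ref{cor:LL}. Given unit vectors $x,y,z$, call a triple $(i,j,k)$ \emph{heavy} if $|x_iy_jz_k|>20/n$, and \emph{light} otherwise. This division was introduced for graphs by Kahn and Szemer\'edi \cite{FKS}; see \cite{FW,ZZ} for tensors with independent entries. Theorem~\ref{thm:compare} will handle the light triples, and Lemma~\ref{lem:spread} the heavy ones.

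A \emph{level} is a power of two in $[n]$. Given an ordering of $[n]$, the elements in positions $a,\dots,2a-1$ are said to have level $a$. A \emph{block of level $c$} is a set $W\times Z\subset[n]^2\times[n]$ obtained as follows. Order the rows, the columns and the symbols arbitrarily, and take a set $I$ of pairs of levels $(a,b)$ with $a,b\le\min\{c,n/20\}$. Let $W$ consist of the cells whose pair of levels is in $I$, and let $Z$ consist of the symbols of level $c$.

\begin{proposition}\label{prop:blocks}
There is a constant $C_1$ such that a.a.s.\ the following holds for every level $c$ and every block $W\times Z$ of level $c$. If $m:=|\LL\cap(W\times Z)|$ is positive, then
\begin{equation}\label{eq:blocks}
m\log\frac{mn}{120|W|c}\le C_1c\log\frac{\e n}c.
\end{equation}
\end{proposition}

\begin{proof}
A block of level $c$ is determined by $I$ and by the sets of rows, columns and symbols of each level $a\le c$. Hence, for some constant $C'$, the number of such blocks is at most
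\[
2^{(1+\log_2c)^2}\prod_{\text{levels }a\le c}(\e n/a)^{3a}\le(\e n/c)^{C'c}.
\]
A block uses at most $n/10$ rows and at most $n/10$ columns. By Lemma~\ref{lem:spread}, it contains $m$ or more triples of $\LL$ with probability at most
\[
\binom{|W|c}{m}\Big(\frac{40}n\Big)^m\le\Big(\frac{120|W|c}{mn}\Big)^m.
\]
For the least $m$ violating \eqref{eq:blocks}, this is at most $(\e n/c)^{-C_1c}$. With $C_1:=C'+1$, the failure probability is at most $\sum_c(\e n/c)^{-c}=O(n^{-1}\log n)$.
\end{proof}

\begin{lemma}\label{lem:heavy}
There is a constant $C''$ such that a.a.s., for all unit vectors $x,y,z$, the sum of $|x_iy_jz_k|$ over the heavy triples of $\LL$ is at most $C''$.
\end{lemma}

\begin{proof}
Permuting the three coordinates preserves the distribution of $\LL$. So we may assume the conclusion of Proposition~\ref{prop:blocks} for all six permutations of the coordinates.

Order the rows by decreasing $|x_i|$, and let $\hat x_a$ be the $a$th largest of these values. Do the same for the columns with $y$ and for the symbols with $z$. A row $i$ of level $a$ has $|x_i|\le\hat x_a\le a^{-1/2}$. Moreover, $a\hat x_a^2\le2\sum_{a/2<i\le a}\hat x_i^2$, so
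\begin{equation}\label{eq:levels}
\sum_{\text{levels }a}a\hat x_a^2\le2,
\end{equation}
and likewise for $y$ and $z$. By symmetry, it suffices to treat the heavy triples whose levels satisfy $a\le b\le c$. For these $b^2\le abc<(n/20)^2$, so $a,b\le\min\{c,n/20\}$.

For $t\in\{1,\frac12,\frac14,\dots\}$ let $W_t$ be the set of cells whose levels $(a,b)$ satisfy $t/2<\hat x_a\hat y_b\le t$. Let $m(t,c)$ count the cells of $W_t$ which have both levels at most $\min\{c,n/20\}$ and hold a symbol of level $c$. By \eqref{eq:levels}, and because a cell holds only one symbol,
\begin{equation}\label{eq:cells}
\sum_tt^2|W_t|\le16,\qquad\sum_cm(t,c)\le|W_t|.
\end{equation}
It is enough to bound the sum of $m(t,c)\,t\hat z_c$ over the pairs $(t,c)$ with $t\hat z_c>1/n$. For such a pair write
\[
m:=m(t,c),\quad N:=\frac nc,\quad\gamma_c:=c\hat z_c^2,\quad u:=\frac t{\hat z_c},\quad\rho:=nt\hat z_c=uN\gamma_c>1.
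\]

Pairs with $u\ge1$ have $mt\hat z_c\le mt^2$, so by \eqref{eq:cells} they contribute at most $16$. Pairs with $m\le120\e\rho|W_t|c/n$ have $mt\hat z_c\le120\e\,t^2|W_t|\gamma_c$, so by \eqref{eq:levels} and \eqref{eq:cells} they contribute $O(1)$.

For every other pair, $m$ counts the triples of $\LL$ in a block with $W\subset W_t$. Hence \eqref{eq:blocks} gives $m\log(\e\rho)\le C_1c\log(\e N)$, that is,
\[
mt\hat z_c\le C_1u\gamma_c\,\frac{\log(\e N)}{\log(\e\rho)}.
\]
Fix $c$ and sum over $t$. The values of $u$ are less than $1$ and belong to a geometric progression with ratio $2$.
\begin{itemize}
\item If $\rho\ge N^{1/4}$, the fraction is at most $4$. These terms sum to $O(\gamma_c)$.
\item The terms with $u\le N^{-1/4}$ sum to $O(\gamma_cN^{-1/4}\log(\e N))=O(\gamma_c)$.
\item If any term remains, then $\gamma_c=\rho/(uN)<N^{-1/2}$. So the remaining terms sum to $O(N^{-1/2}\log(\e N))$.
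\end{itemize}
Each of the three bounds sums to $O(1)$ over the levels $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Let $\Lambda(x,y,z)$ be the trilinear form inside the absolute value in the definition of $\lambda(\LL)$. Take a $\frac16$-net $\mathcal N$ of the unit sphere of $\R^n$ with $|\mathcal N|\le13^n$. By trilinearity, $\lambda(\LL)\le2\max_{\mathcal N^3}|\Lambda|$.

Fix $x,y,z\in\mathcal N$. Let $f(i,j,k):=nx_iy_jz_k/20$ on light triples and $f:=0$ on heavy ones. Then $|f|\le1$ and $\sum f^2\le n^2$. Put $\bar f:=n^{-1}\sum f$. Since $\e^w\le1+w+w^2$ for $|w|\le1$, we have $\E\,\e^{f(\X)}\le\e^{\bar f+n}$. Theorem~\ref{thm:compare}, applied to $f$ and $-f$, and Markov's inequality give
\[
\Prob\big(|f(\LL)-\bar f|>Bn\big)\le2\exp\{Cn+n/2-Bn/2\}.
\]
For a large constant $B$ this is $o(13^{-3n})$. So a.a.s., for all $x,y,z\in\mathcal N$, the light triples contribute at most $20B$ to $|\Lambda(x,y,z)|$.

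By Lemma~\ref{lem:heavy}, a.a.s.\ the heavy triples contribute at most
\[
C''+\frac1n\sum_{\text{heavy }(i,j,k)\in[n]^3}|x_iy_jz_k|\le C''+\frac1{20}\sum_{i,j,k}x_i^2y_j^2z_k^2=C''+\frac1{20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LL}]
For (i), apply Theorem~\ref{thm:eigen} to the normalized indicator vectors of $T_1,T_2,T_3$.

For (ii), increase $C$ so that for every $n$ there is a Latin square $L$ with $\lambda(L)\le C$. Write $i\circ j:=L(i,j)$. The set
\[
A:=\big\{(i_1,\dots,i_{q+1}):(\cdots((i_1\circ i_2)\circ i_3)\cdots)\circ i_q=i_{q+1}\big\}
\]
is a $q$-dimensional permutation. Define $x*y\in\R^n$ by $(x*y)_k:=\sum_{i\circ j=k}x_iy_j$, and let $x^\perp$ be the component of $x$ orthogonal to the constant vectors. We have $\Sigma(x*y)=\Sigma x\,\Sigma y$, and $x*y$ is constant whenever $x$ is. Therefore
\[
\|(x*y)^\perp\|=\|(x^\perp*y)^\perp\|\le C\|x^\perp\|\,\|y\|.
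\]
Let $x^{(i)}$ be the indicator vector of $T_i$, and let $w:=(\cdots(x^{(1)}*x^{(2)})*\cdots)*x^{(q)}$. By induction, $\Sigma w=\prod_{i\le q}|T_i|$ and $\|w^\perp\|\le C^{q-1}\prod_{i\le q}|T_i|^{1/2}$. Since
\[
|A\cap T|=\langle w,x^{(q+1)}\rangle=\frac{\vol(T)}n+\langle w^\perp,x^{(q+1)}\rangle,
\]
the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Remaining proofs}\label{sec:remaining}

Bounding entropy by exposure in a random order is the method of Radhakrishnan \cite{R}; see Cuckler and Kahn \cite{CK} for a weighted version, and Linial and Luria \cite{LL14} for Latin squares. To remove its first error term, we give less weight to symbols which have many other places to go.

\begin{proof}[Proof of Proposition~\ref{prop:middle}]
Write $\Gamma:=\Gamma_d$, $S:=\{j_1,\dots,j_s\}$, $u:=j_s$, and
\[
\mu:=\frac{ds}n,\qquad\theta:=\frac{(n-d)(n-s)}{n(n-1)}\in[0,1].
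\]
Note that $5\le\mu\le n$. The available symbols are the $M_d(v)$ with $v\in S$ and either $v=u$ or $u\to v$. Let $\alpha$ be their number, and let $\beta_v$ be the number of neighbors of $M_d(v)$ in $S$ in the graph $G_d$. Thus $\alpha-1$ is the out-degree of $u$ in $\Gamma[S]$, and $\beta_v-1$ is the in-degree of $v$ there. Put
\[
z_v:=\frac{\alpha+\beta_v}\mu-2\ge-2.
\]
This number can be computed from the symbol $M_d(v)$ and the conditioning in $h_{d,s}$, without knowing $v$. Hence \eqref{eq:gibbs} and Jensen's inequality give
\begin{equation}\label{eq:score}
h_{d,s}\le\E z_u+\log\E\Big(\e^{-z_u}+\sum_{v\in S:\,u\to v}\e^{-z_v}\Big).
\end{equation}
We shall use the inequality
\begin{equation}\label{eq:taylor}
\e^{-z}\le1-z+z^2/2+2|z|^3,\qquad z\ge-2.
\end{equation}
We also use the fact that a hypergeometric variable with mean $O(\mu)$ has variance $O(\mu)$ and third absolute central moment $O(\mu^{3/2})$.

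Given $\Gamma$ and $u$, both $\alpha-1$ and $\beta_u-1$ are hypergeometric with mean
\[
\frac{(d-1)(s-1)}{n-1}=\mu+\theta-1.
\]
Consequently
\begin{equation}\label{eq:true}
\E z_u=2\theta/\mu,\qquad\E\,\e^{-z_u}\le1+O(1/\mu).
\end{equation}

Next condition on $\Gamma$, on $u$, and on the event that a given out-neighbor $v$ of $u$ lies in $S$. Then $S\setminus\{u,v\}$ is a uniform $(s-2)$-subset of the other $n-2$ columns. The variables $\alpha-2$ and $\beta_v-2$ are the sizes of its intersections with two fixed sets of size $d-2$. So each of $\alpha,\beta_v$ has mean
\[
2+\frac{(d-2)(s-2)}{n-2}=\mu+2\theta+O(1/n)
\]
and variance
\[
\frac{(s-2)(n-s)(d-2)(n-d)}{(n-2)^2(n-3)}\le\mu\theta+O(1).
\]
Their covariance is
\begin{equation}\label{eq:cov}
\frac{(s-2)(n-s)}{(n-2)(n-3)}\left(c_{uv}-\frac{(d-2)^2}{n-2}\right),\qquad c_{uv}:=|\{w:u\to w\to v\}|.
\end{equation}

To bound $c_{uv}$ on average, fix $\Y$ and $i_d$. Label each ordered pair $(j,j')$ of distinct columns by the row in which column $j$ holds the symbol $M_d(j')$. The pair is an arc of $\Gamma$ exactly when its label is in $\{i_1,\dots,i_{d-1}\}$, which is a uniform $(d-1)$-subset of the other $n-1$ rows. Pairs with the same first column, or the same second column, have different labels. So among $(u,w)$, $(w,v)$ and $(u,v)$, only the first two can share a label, and for given $u,w$ this happens for at most one $v$. It follows that
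\[
\E\,\frac1{n(d-1)}\sum_{u\to v}c_{uv}\le\frac{(d-2)(d-3)}{n-3}+\frac{d-2}{n-2}\le\frac{(d-2)^2}{n-2}+1,
\]
where the sum is over all arcs of $\Gamma$. Hence \eqref{eq:cov}, averaged over $\Gamma$ and its arcs, is at most $1$.

With the same averaging, the conditional moments of $z_v$ therefore satisfy
\[
\E z_v=\frac{4\theta}\mu+O(\mu^{-2}),\qquad\E z_v^2\le\frac{2\theta}\mu+O(\mu^{-2}),\qquad\E|z_v|^3=O(\mu^{-3/2}).
\]
Each of the $d-1$ out-neighbors of $u$ lies in $S$ with probability $(s-1)/(n-1)$. By \eqref{eq:taylor} and \eqref{eq:true}, the expectation under the logarithm in \eqref{eq:score} is at most
\[
1+O(1/\mu)+(\mu+\theta-1)\Big(1-\frac{3\theta}\mu+O(\mu^{-3/2})\Big)=\mu-2\theta+O(\mu^{-1/2}).
\]
So the logarithm is at most $\log\mu-2\theta/\mu+O(\mu^{-3/2})$, and the middle term cancels $\E z_u$.
\end{proof}

For the last steps of a row we pass to the binomial digraph. The correction for the number of arcs in the next proof is suggested by the work of Janson \cite{J}, who showed that the number of edges of a binomial random graph accounts for the main fluctuations of its number of perfect matchings.

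\begin{proof}[Proof of Proposition~\ref{prop:last}]
Write $t:=t_d$, $p:=p_d$, $S:=\{j_1,\dots,j_t\}$ and $\delta:=1/(tp)$. Since $d/(2n)\le p\le d/n$, we have $\delta\le2d^{-1/4}\le1$.

For a digraph $\Gamma$ on $S$, let $|\Gamma|$ be its number of arcs. Let $\per\Gamma$ be the number of permutations $\sigma$ of $S$ such that $v\to\sigma(v)$ whenever $\sigma(v)\ne v$. The graph $G_d$ has exactly $\per\Gamma_d[S]$ perfect matchings between $S$ and $M_d(S)$. Therefore
\[
\sum_{s\le t}h_{d,s}\le\E\log\per\Gamma_d[S].
\]

The set $S$ is independent of $\Gamma_d$, and it contains a given pair of columns with probability at most $(t/n)^2\le4d^{-3/2}$. Also $\E|\Gamma_d[S]|=t(t-1)p$. For each value of $S$ apply \eqref{eq:dv} with $\psi(\Gamma):=\log\per\Gamma-\delta|\Gamma|$, and then average using \eqref{eq:shearer}. This gives
\begin{equation}\label{eq:tobinomial}
\E\log\per\Gamma_d[S]\le4d^{-3/2}\kappa_d+\delta t(t-1)p+\log\E\,\e^{\psi(B_d[S])}.
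\end{equation}

Put $w:=1-p+p\e^{-\delta}$ and $p':=p\e^{-\delta}/w$. Then
\[
\e^{-p\delta}\le w\le\e^{-p\delta+p\delta^2/2}\le1,\qquad p\e^{-\delta}\le p'\le p\e^{-\delta+p\delta}.
\]
At most $t!/k!$ permutations of $S$ have exactly $k$ fixed points. Hence
\[
\E\,\e^{\psi(B_d[S])}=w^{t(t-1)}\sum_\sigma(p')^{|\{v:\sigma(v)\ne v\}|}\le w^{t(t-1)}\,t!\,(p')^t\,\e^{1/p'}.
\]
So the last two terms of \eqref{eq:tobinomial} add up to at most
\[
\log(t!\,p^t)+\frac{t^2p\delta^2}2-t\delta+tp\delta+\frac{\e^\delta}p=\log(t!\,p^t)+\frac1{2p}+\frac{\e^\delta-1}p+1.
\]
To finish, note that $\log(t!\,p^t)\le\sum_{s\le t}\log(ds/n)$, that $1/(2p)\le n/(2d)+O(nd^{-2})$, and that $(\e^\delta-1)/p=O(nd^{-5/4})$.
\end{proof}

\section{Concluding Remarks}

\begin{remark}
Theorem~\ref{thm:eigen} and Corollary~\ref{cor:LL}(i) are best possible up to the constant. In any Latin square, take one row, $\lfloor n/2\rfloor$ columns, and the symbols in the resulting cells. For this box the left-hand side of \eqref{eq:LL} is at least $\frac12\sqrt{\vol(T)}$. We have not tried to optimize $C$.
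\end{remark}

\begin{remark}
The rows of $\LL$ form a random $1$-factorization of $K_{n,n}$. Taking $x$ in Theorem~\ref{thm:eigen} to be a normalized indicator vector shows that a.a.s., for every $d$, the union of \emph{any} $d$ of the factors has second singular value at most $C\sqrt d$.
\end{remark}

\begin{remark}
The factor $\e^{Cn}$ in Theorem~\ref{thm:compare} is harmless in a union bound over a net, but it hides all events of probability much larger than $\e^{-n}$. We do not know whether it can be removed, possibly after replacing $1/2$ by a smaller constant.
\end{remark}

\begin{remark}
For $q\ge3$, Corollary~\ref{cor:LL} gives existence only. The permutations it produces are compositions of Latin squares, and our proof says nothing about a uniformly random one, since we lack analogues of Theorem~\ref{thm:gurvits} and Lemma~\ref{lem:spread}. We expect the conclusion to hold nonetheless.
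\begin{conjecture}
For every $q\ge3$ there is a constant $C_q$ such that a uniformly random $q$-dimensional permutation of order $n$ satisfies \eqref{eq:LL} a.a.s.
\end{conjecture}
\end{remark}

\end{document}
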